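\documentclass[twoside]{amsart}
\usepackage{a4,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{corollarymain}[mainthm]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hy}{\mathbb H}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\calE}{\mathcal E}
\newcommand{\ep}{\varepsilon}
\newcommand{\rad}{\mathsf r}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Dil}{Dil}

\begin{document}

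\title[A uniform dimension gap for random walks]{A uniform dimension gap for random walks on discrete groups of hyperbolic isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a uniform version of the singularity conjecture. For every $N$ there is $\ep>0$ such that the hitting measure of any non-elementary random walk with at most $N$ atoms, on any Fuchsian or Kleinian group, has codimension at least $\ep$ in the sphere at infinity. The constant depends on neither the group, the generators, nor their probabilities. The same holds in every dimension for groups with bounded torsion. In particular, Green metrics of walks with $N$ atoms stay a definite distance away from all of Teichm\"uller space, although Green metrics are dense in the space of metric structures. The main tool is an inequality between the dimension of the hitting measure and the excursions of the walk in an elementary subgroup.
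\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ be a finitely supported probability measure on $\Isom(\Hy^n)$ whose support generates a non-elementary discrete group $\G$. The random walk driven by $\mu$ converges to the sphere $\partial\Hy^n$, and the law $\nu$ of its limit is the \emph{hitting measure}. Its dimension is
\[
\dim\nu=h(\mu)/\ell(\mu)\le n-1,
\]
where $h$ is the asymptotic entropy and $\ell$ is the drift. The \emph{singularity conjecture} of Kaimanovich and Le Prince \cite{KLP} asserts that $\nu$ is singular with respect to Lebesgue measure. It was recently proved for Fuchsian groups by B\'enard \cite{Ben} and by Kosenko and Tiozzo \cite{KT}, and for a large class of higher-dimensional lattices by Bogachev \cite{Bog}.

These results concern one walk at a time, and the dimension can in fact come arbitrarily close to $n-1$. For instance, this follows from the density of Green metrics proved by Cantrell, Mart\'inez-Granado and Reyes \cite{CMGR}, whose walks are spread over larger and larger spheres. One could also try to reach full dimension with a fixed number of atoms, by letting the weights degenerate, by choosing longer generators, or by changing the group. We show that none of this is possible.

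\subsection{A uniform gap}

\begin{mainthm}[Uniform dimension gap]\label{thm:main}
For all integers $n\ge2$ and $N,q\ge1$ there is $\ep>0$ with the following property. Let $\mu$ be a probability measure on $\Isom(\Hy^n)$ with at most $N$ points in its support, which generate a non-elementary discrete group $\G$. If $n\ge4$, assume that the finite subgroups of $\G$ have order at most $q$. Then
\[
\dim\nu\le n-1-\ep,\qquad\text{that is,}\qquad h(\mu)\le(n-1-\ep)\,\ell(\mu).
\]
\end{mainthm}

The measure need not be symmetric, and its support need not generate $\G$ as a semigroup. The group need not be a lattice or geometrically finite. For discrete subgroups of $\PSL(2,\R)$ and $\PSL(2,\mathbb C)$ there is no condition on torsion, and $\ep$ depends on $N$ alone. For torsion-free groups it depends on $n$ and $N$ alone.

The dependence on $N$ cannot be removed; see Section~\ref{subsec:green}. Discreteness cannot be removed either, since there are finitely supported walks on dense subgroups of $\PSL(2,\R)$ with absolutely continuous hitting measure \cite{BPS,Bou}. Our proof does not give an explicit value of $\ep$. We also do not know whether the bound on torsion is needed when $n\ge4$.

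\subsection{Green metrics}

Suppose that $\G$ is a hyperbolic group and that $\mu$ is \emph{admissible}, meaning that its support generates $\G$ as a semigroup. The Green metric $d_\mu(x,y)$ is minus the logarithm of the probability that the walk started at $x$ visits $y$. It defines a point $[d_\mu]$ in the space of metric structures on $\G$ studied in \cite{CMGR}. This space carries the distance
\[
\Delta([d],[d'])=\log\bigl(\Dil(d,d')\Dil(d',d)\bigr),
\]
where $\Dil(d,d')$ is the supremum of the ratio of stable translation lengths for $d$ and $d'$. By \cite[Theorem~8.1]{CMGR}, every symmetric metric structure is a limit of Green metrics of finitely supported walks. Theorem~\ref{thm:main} gives the following counterpart.

\begin{corollarymain}\label{cor:green}
For all $n$ and $N$ there is $\ep>0$ with the following property. Let $\G$ be the fundamental group of a closed hyperbolic $n$-manifold, let $d$ be its orbit metric in $\Hy^n$, and let $\mu$ be an admissible probability measure on $\G$ with at most $N$ atoms. Then $\Delta([d_\mu],[d])\ge\ep$.
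\end{corollarymain}

Thus, for a surface group, the Green metrics of all walks with at most $N$ atoms lie outside a uniform neighborhood of the whole Teichm\"uller space.

\subsection{Related work}

Furstenberg \cite{Fur71} constructed infinitely supported walks on lattices whose hitting measure is Lebesgue. For non-uniform lattices, singularity in the finitely supported case goes back to Guivarc'h and Le Jan \cite{GLJ}; see also \cite{BHM,RT}, and \cite{KZ} for infinite covolume. The theorems of \cite{Ben,KT} settle cocompact Fuchsian groups. The theorem of \cite{Bog} covers admissible walks on cocompact lattices that contain a convex cocompact subgroup of codimension one, which includes all cocompact lattices when $n=3$. None of these results gives a bound that is uniform in the walk or in the group. For word metrics on a fixed hyperbolic group, Gou\"ezel, Math\'eus and Maucourant \cite{GMM} studied the ratio $h/\ell$ as the weights vary on a fixed finite set. Convergence of Kleinian groups was applied to the singularity problem in \cite{BKT}.

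\subsection{Ideas of the proof}

We argue by contradiction, starting from a sequence of walks whose dimensions tend to $n-1$. The difficulty is that such a sequence need not have a useful limit. The generators may leave every compact set, and the weights may concentrate on an elementary subgroup $E$, in which case $h/\ell$ may tend to $0/0$.

Both phenomena are controlled by Proposition~\ref{prop:key}. When the walk makes a long excursion in a coset of $E$, its limit geodesic either follows an axis or heads straight into a thin region. During that time the near future of the geodesic can be predicted from its past. We show that the predictable time is bounded below in terms of the entropy of the excursion, with constants independent of the group. On the other hand, a measure of nearly full dimension has few predictable times. This is in the spirit of the bounds for entropy in a cusp \cite{EKP}.

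A limit can then be extracted as in J\o rgensen's work \cite{Jor}, and it satisfies $h=(n-1)\ell$. We have no control over the limit group, and the limit measure need not be admissible, so the results quoted above do not exclude it. We exclude it in Theorem~\ref{thm:strict}. The proof adapts the factorization of the harmonic current across a wall from \cite{KT} and the von Neumann dimension count from \cite{Bog}. To dispense with a subgroup of codimension one, we put the lattice in a random position relative to a fixed hyperplane.

\subsection*{Organization}

Section~\ref{sec:prelim} collects facts on discrete groups, random walks and dimension. Section~\ref{sec:predictable} proves the inequality for excursions, and Section~\ref{sec:strict} treats a single walk. Theorem~\ref{thm:main} and Corollary~\ref{cor:green} are proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

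Write $X=\Hy^n$, $m=n-1$ and $G=\Isom(X)$, and fix $o\in X$. We use the upper half-space model, so $\partial X=\R^m\cup\{\infty\}$, and put $c_\xi(t)=(\xi,e^{-t})$ for $\xi\in\R^m$. Geodesics have unit speed.

Fix $q$, taking $q=120$ when $n\le3$. Let $\mathscr G$ be the class of all discrete subgroups of $G$ if $n\le3$, and of those whose finite subgroups have order at most $q$ if $n\ge4$. In Sections~\ref{sec:prelim} and~\ref{sec:predictable}, the letter $C$ denotes constants that depend only on $n$ and $q$.

\subsection{Discrete groups}

A discrete subgroup of $G$ is \emph{elementary} if its limit set has at most two points. Equivalently, it is virtually abelian. We use three known results.

\begin{enumerate}
\item[(F1)] (Margulis lemma.) There is $\ep_0=\ep_0(n)\in(0,1)$ such that a discrete group generated by elements that move a common point by at most $\ep_0$ is elementary.
\item[(F2)] (Uniform Tits alternative \cite{Bre}.) If a finite set $S\subset G$ generates a non-elementary discrete group, then two words of length at most $C$ in $S^{\pm1}$ freely generate a free group.
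\item[(F3)] (\cite[Theorem~1.4]{BF}.) If $S\subset G$ is finite and every element of $S\cup S^2$ has translation length at most $L$, then some point of $X$ is moved at most $L+C$ by every element of $S$.
\end{enumerate}

We call a group \emph{large} if it has more than $q$ elements.

\begin{lemma}\label{lem:maximal}
Let $\G\in\mathscr G$. Every large elementary subgroup $A<\G$ lies in a unique maximal elementary subgroup $E(A)$, and $E(A)$ is its own normalizer. In particular, if $g\in\G$ and $\langle A,gAg^{-1}\rangle$ is elementary, then $g\in E(A)$.
\end{lemma}

\begin{proof}
If $A$ is infinite, take the stabilizer of its limit set. If $A$ is finite, then $n\le3$, and $A$ contains a rotation of order greater than $30$. By the classification of elementary discrete groups in these dimensions, every such group containing this rotation preserves its fixed point ($n=2$) or its axis ($n=3$). Take the stabilizer of this point or axis. In each case the set being stabilized is determined by $E(A)$, so it is preserved by the normalizer. For the last assertion, uniqueness gives $E(A)=gE(A)g^{-1}$.
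\end{proof}

\subsection{Random walks}\label{subsec:walks}

Let $\mu$ have finite first moment, and suppose its support generates a non-elementary discrete group $\G$. Let $(w_j)_{j\in\Z}$ be the bilateral walk: $w_0=1$, and the increments $w_{j-1}^{-1}w_j$ are independent with law $\mu$. Write $H$ for Shannon entropy, and set
\[
h(\mu)=\inf_{j\ge1}\frac{H(\mu^{*j})}{j},\qquad \ell(\mu)=\lim_{j\to\infty}\frac{d(o,w_jo)}{j}.
\]
Both numbers are positive and finite, and they do not change when $\mu$ is replaced by its reflection $\check\mu(g)=\mu(g^{-1})$.

The following facts are standard \cite{Fur63,Kai}. Almost surely $w_jo$ converges to a point $\xi^\pm\in\partial X$ as $j\to\pm\infty$. These points are independent and have non-atomic laws. The law $\nu$ of $\xi^+$ is the unique $\mu$-stationary probability measure. If $c$ is the geodesic from $\xi^-$ to $\xi^+$ and $c(t_j)$ is the projection of $w_jo$ to $c$, then $t_j/j\to\ell(\mu)$. Finally,
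\begin{equation}\label{eq:furstenberg}
\ell(\mu)=\sum_g\mu(g)\int b_\xi(g^{-1}o)\,d\nu(\xi),\qquad b_\xi(x)=d(o,x)-2(x\mid\xi)_o,
\end{equation}
where $(\cdot\mid\cdot)_o$ is the Gromov product. By \cite{Tan}, $\nu$ is exact dimensional, with $\dim\nu=h(\mu)/\ell(\mu)$.

\subsection{Inducing}\label{subsec:inducing}

Suppose now that $\mu$ is finitely supported. Let $\gamma(\mu)$ be the largest $t>0$ such that the atoms of mass at least $t$ generate a non-elementary group. For an elementary subgroup $E<\G$, put
\begin{equation}\label{eq:rho}
p=\mu(\G\setminus E),\qquad \rho=p\sum_{j\ge0}(\mu|_E)^{*j},\qquad \sigma=p^{-1}\mu|_{\G\setminus E}.
\end{equation}
Note that $p\ge\gamma(\mu)$, and that $\rho$ and $\sigma$ are probability measures. Observing the walk just after each increment outside $E$ gives the \emph{induced walk} $(x_i)$, with step distribution $\rho*\sigma$. This measure has finite first moment, its support generates $\G$, its hitting measure is $\nu$, and its drift is $\ell(\mu)/p$. The dimension formula gives
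\begin{equation}\label{eq:inducedentropy}
\dim\nu\cdot\frac{\ell(\mu)}p=h(\rho*\sigma)\le H(\rho)+\log\#\supp\mu.
\end{equation}

\begin{lemma}\label{lem:escape}
The probability that $x_i\notin E$ for all $i\ge1$ is at least $\gamma(\mu)/(Cp)$.
\end{lemma}

\begin{proof}
Let $P$ be the Markov operator of $\mu$ on $\ell^2(E\backslash\G)$. Since $E$ is amenable, this representation is weakly contained in the regular one. Apply (F2) to the atoms of mass at least $\gamma(\mu)$, and use the spectral gap of the regular representation of a free group. This gives
\[
\operatorname{Re}\langle(1-P)u,u\rangle=\frac12\sum_g\mu(g)\|u-gu\|^2\ge\frac{\gamma(\mu)}C\|u\|^2 .
\]
Hence $\|(1-tP)^{-1}\|\le C/(t\gamma(\mu))$ for $0<t<1$. Letting $t\to1$, the expected number of $j\ge0$ with $w_j\in E$ is at most $C/\gamma(\mu)$. At each such time the walk leaves $E$ with probability $p$, and each $i\ge0$ with $x_i\in E$ corresponds to exactly one exit. So the expected number of these $i$ is at most $Cp/\gamma(\mu)$. By the Markov property, this expectation is the reciprocal of the probability in the statement.
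\end{proof}

\subsection{Measures of nearly full dimension}

For a probability measure $\nu$ on $\R^m$, let $\nu^{(k)}$ be the measure that is uniform on each dyadic cube of side $2^{-k}$ and gives it the same mass as $\nu$. The next lemma is a standard use of entropy averages; compare \cite{HS}.

\begin{lemma}\label{lem:scales}
If $\nu$ has exact dimension $m-\epsilon$, then for every integer $r\ge1$,
\[
\limsup_{K\to\infty}\frac1K\sum_{k=0}^{K-1}\|\nu^{(k+r)}-\nu^{(k)}\|_{\mathrm{TV}}\le\sqrt{r\epsilon}.
\]
\end{lemma}

\begin{proof}
By decomposing $\nu$, we may assume it is carried by one dyadic unit cube. Its entropy $H_k$ for the partition of level $k$ satisfies $H_k/k\to(m-\epsilon)\log2$. The relative entropy of $\nu^{(k+r)}$ with respect to $\nu^{(k)}$ equals $rm\log2-(H_{k+r}-H_k)$. Its average over $k<K$ therefore tends to $r\epsilon\log2$. Now apply the inequalities of Pinsker and Cauchy--Schwarz.
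\end{proof}

\section{Predictable times}\label{sec:predictable}

In this section $\mu$ is finitely supported, and its support generates a non-elementary group $\G\in\mathscr G$. We fix a large maximal elementary subgroup $E<\G$ and keep the notation \eqref{eq:rho}. We write $\gamma=\gamma(\mu)$, $\ell=\ell(\mu)$ and $\epsilon=m-\dim\nu$. Our goal is the following result. Recall that $C$ depends only on $n$ and $q$.

\begin{proposition}\label{prop:key}
\leavevmode
\begin{enumerate}
\item For every integer $r\ge1$,
\[
\gamma\,\bigl(H(\rho)-Cr\bigr)\le C\ell\,\bigl(2^{-r}+\sqrt{r\epsilon}\bigr).
\]
\item If $g\in E$ has translation length $\lambda\ge1$, then
\[
\gamma\,\min\{\rho(1),\rho(g^{2q+3})\}\,(\lambda-C)\le C\ell .
\]
\end{enumerate}
\end{proposition}

\subsection{Definition and disjointness}

The group $E$ preserves a \emph{core} $Z$. This is a chosen fixed point in $X$ if $E$ is finite, the fixed point in $\partial X$ if $E$ is parabolic, and the axis if $E$ has two limit points. Let $f$ be the distance to $Z$ or, in the parabolic case, a Busemann function decreasing towards $Z$. It is convex and $E$-invariant. If $Z$ is a line, let $l$ be the least translation length that is at least $1$ among elements of $E$. Otherwise put $l=0$.

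Set $\delta=\ep_0/6$ and fix an integer $r\ge1$.

\begin{definition}
For a geodesic $c\colon\R\to X$ we define two sets of times.
\begin{itemize}
\item $T(c)$ consists of those $t$ such that more than $q$ elements of $E$ move $c(t)$ by at most $4\delta$, and $f(c(t+r))\le f(c(t))-r+1$.
\item If $Z$ is a line, $A(c)$ consists of those $t$ such that some parameterization $z$ of $Z$ satisfies $d(c(s),z(s))\le\delta$ for all $s\in[t-(q+1)l,\,t+r]$. Otherwise $A(c)$ is empty.
\end{itemize}
For $x\in\G$, the sets $T(x^{-1}c)$ and $A(x^{-1}c)$ depend only on the coset $xE$. A time is \emph{predictable} for $c$ if it belongs to one of them for some $x$.
\end{definition}

\begin{lemma}\label{lem:disjoint}
Let $x\in\G$. Each of the following conditions implies $x\in E$.
\begin{enumerate}
\item Some point is moved at most $\ep_0$ by more than $q$ elements of $E$ and by more than $q$ elements of $xEx^{-1}$.
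\item The core is a line, and there are parameterizations $z$ of $Z$ and $z'$ of $xZ$ with $d(z(s),z'(s))\le\ep_0/2$ for $0\le s\le(q+1)l$.
\end{enumerate}
Consequently, for a fixed geodesic $c$, the sets $T(x^{-1}c)$ with $xE\in\G/E$ are pairwise disjoint, and so are the sets $A(x^{-1}c)$.
\end{lemma}

\begin{proof}
In case (1), all these elements generate an elementary group by (F1). It contains large subgroups of both $E$ and $xEx^{-1}$, so Lemma~\ref{lem:maximal} applies.

In case (2), choose $w\in E$ and $w'\in xEx^{-1}$ with $wz(s)=z(s+l)$ and $w'z'(s)=z'(s+l)$. For $0\le j\le q$, the element $u_j=w^{-j}(w')^j$ moves both $z(0)$ and $z(l)$ by at most $\ep_0$. If two of the $u_j$ coincide, then $w$ and $w'$ have a common nontrivial power. So $xZ=Z$, and $x\in E$.

Otherwise $U=\langle u_0,\dots,u_q\rangle$ is large. The elements $u_j$ and $w^{-1}u_jw$ all move $z(0)$ by at most $\ep_0$. By (F1) and Lemma~\ref{lem:maximal}, we have $w\in E(U)$, and hence $w'=wu_1\in E(U)$. Thus $E=E(U)=xEx^{-1}$, and again $x\in E$.
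\end{proof}

Let $\theta$ be the lower density, as $t\to+\infty$, of the predictable times of the geodesic from $\xi^-$ to $\xi^+$ determined by the bilateral induced walk. We estimate $\theta$ from both sides.

\subsection{The upper bound}

\begin{lemma}\label{lem:upper}
We have $\bbE\,\theta\le C2^{-r}+\sqrt{r\epsilon}$.
\end{lemma}

\begin{proof}
Let $Q$ be a dyadic cube of side $2^{-k}$. Call $\xi\in Q$ \emph{marked at level $k$} if there are a time $t\in[k\log2,(k+1)\log2)$ and a geodesic $c$ such that $t$ is predictable for $c$ and
\[
d(c(s),c_\xi(s))\le\delta\quad\text{for all }s\ge t-(q+1)l.
\]
We claim that the marked points of $Q$ lie in at most $C$ dyadic cubes of side $2^{-k-r}$.

We first bound the number of cosets $xE$ that can occur. All the points $c(t)$ lie in a set of diameter at most $C$. For times of type $T$, two such points at distance at most $\delta$ correspond to the same coset, by Lemma~\ref{lem:disjoint}(1). For times of type $A$, let $z$ be the relevant parameterization of $xZ$. Vertical geodesics approach one another as they rise, so the pair $\bigl(z(t-(q+1)l),z(t)\bigr)$ lies in a product of two sets of diameter at most $C$. If two such pairs are $\delta$-close, they correspond to the same coset, by convexity of the distance and Lemma~\ref{lem:disjoint}(2). So at most $C$ cosets occur.

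Now fix the coset. For type $T$, the function $f\circ x^{-1}$ drops by at least $r-1$ along a segment of length $r$. By thinness of triangles, $c(t+r)$ is then within $C$ of the geodesic from $c(t)$ that heads straight to $xZ$, at distance $r$ from $c(t)$. For type $A$, the point $c(t+r)$ is within $\delta$ of $xZ$ and at distance $r$ from $c(t)$. In either case all the points $c(t+r)$ lie in at most two balls of radius $C$. The corresponding points $\xi$ lie in two Euclidean balls of radius $Ce^{-r}2^{-k}$, which proves the claim.

Let $B_k$ be the union of the cubes of side $2^{-k-r}$ that contain a point marked at level $k$. Then $\nu^{(k)}(B_k)\le C2^{-r}$ and $\nu(B_k)=\nu^{(k+r)}(B_k)$. Parameterize the geodesic from $\xi^-$ to $\xi^+$ so that its distance to $c_{\xi^+}(t)$ tends to zero. For large $k$, if it has a predictable time in $[k\log2,(k+1)\log2)$, then $\xi^+\in B_k$. By Fatou's lemma,
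\[
\bbE\,\theta\le\liminf_{K\to\infty}\frac1K\sum_{k<K}\nu(B_k),
\]
and Lemma~\ref{lem:scales} finishes the proof.
\end{proof}

\subsection{The lower bound}

For distinct $\eta,\zeta\in\partial X$, let $c$ be the geodesic from $\eta$ to $\zeta$, and put
\[
\calE(\eta,\zeta)=|T(c)|+|A(c)|,
\]
where $|\cdot|$ is Lebesgue measure. Call a pair $(\eta,\xi)$ \emph{generic} if neither point is in the limit set of $E$ and $\eta\notin E\xi$. Define
\[
\calE_*=\inf_{(\eta,\xi)\text{ generic}}\ \sum_{g\in E}\rho(g)\,\calE(\eta,g\xi).
\]

\begin{lemma}\label{lem:lower}
Almost surely, $\theta\ge\gamma\calE_*/(C\ell)$.
\end{lemma}

\begin{proof}
Let $c$ be the geodesic from $\xi^-$ to $\xi^+$, and let $c(t_i)$ be the projection of $x_io$ to it. Then $t_i/i\to\ell/p$. Let $L_i$ be the event that $x_jE\ne x_iE$ for all $j>i$. The cosets $x_iE$ for which $L_i$ holds are distinct, so the corresponding sets $T(x_i^{-1}c)$ are disjoint by Lemma~\ref{lem:disjoint}. For each $R>0$, the sequence
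\[
\mathbf 1_{L_i}\,\bigl|T(x_i^{-1}c)\cap[t_i-R,t_i+R]\bigr|
\]
is stationary and ergodic. Apply the ergodic theorem and let $R\to\infty$. This gives $\theta\ge(p/\ell)\,\bbE[\mathbf 1_{L_0}|T(c)|]$. The same argument applies to $A$, so
\[
\theta\ge\frac p{2\ell}\,\bbE\bigl[\mathbf 1_{L_0}\,\calE(\xi^-,\xi^+)\bigr].
\]
Write $x_1=gs$, where $g$ and $s$ are independent with laws $\rho$ and $\sigma$, and write $\xi^+=g\xi'$. Since $g\in E$, the event $L_0$ does not depend on $g$. Thus $g$ is independent of $(\xi^-,\xi',\mathbf 1_{L_0})$. The pair $(\xi^-,\xi')$ is almost surely generic, because its entries are independent and non-atomic. So the expectation is at least $\bbP(L_0)\,\calE_*$, and we conclude by Lemma~\ref{lem:escape}.
\end{proof}

\subsection{Counting short excursions}

It remains to bound $\calE_*$ from below. For $\eta$ outside the limit set of $E$, let $\rad_\eta(a)$ be the point with $f=a$ on the geodesic from $\eta$ that heads straight to $Z$. Here $a\in\R$ in the parabolic case, and $a\ge0$ otherwise. The nearest point projections to the convex sets $\{f\le a\}$ are $1$-Lipschitz and $E$-equivariant. Hence
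\begin{equation}\label{eq:monotone}
g\,\rad_\eta=\rad_{g\eta}\ \text{ for }g\in E,\qquad\text{and}\qquad a\mapsto d(\rad_\eta(a),\rad_\zeta(a))\ \text{ is non-decreasing.}
\end{equation}
Let $c$ be the geodesic between two such points $\eta$ and $\zeta$, and let $b=\min f\circ c$. We use three standard properties of projections to convex sets in $X$.
\begin{enumerate}
\item[(P1)] For a suitable parameterization, $d(c(-a),\rad_\eta(a))\le\delta$ for all $a\ge b+C_0$, where $C_0$ depends only on $\delta$.
\item[(P2)] We have $d(\rad_\eta(b),\rad_\zeta(b))\le C$, unless $Z$ is a line and $b\le1$.
\item[(P3)] If $Z$ is a line, then $c$ stays $\delta$-close to a parameterization of $Z$ on an interval of length at least $d(\rad_\eta(0),\rad_\zeta(0))-C$.
\end{enumerate}
In particular, when $Z$ is a line,
\begin{equation}\label{eq:axial}
\calE(\eta,\zeta)\ge d(\rad_\eta(0),\rad_\zeta(0))-(q+1)l-r-C.
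\end{equation}

\begin{lemma}\label{lem:count}
For every generic pair $(\eta,\xi)$ and every $s\ge0$,
\[
\#\{g\in E:\calE(\eta,g\xi)\le s\}\le Ce^{n(s+r)}.
\]
\end{lemma}

\begin{proof}
Denote this set by $\Sigma$, and assume it is nonempty. For $g\in\Sigma$, let $b(g)$ be the minimum of $f$ on the geodesic from $\eta$ to $g\xi$. Call a point \emph{thick} if at most $q$ elements of $E$ move it by at most $2\delta$. By \eqref{eq:monotone}, if $\rad_\eta(a)$ is thick, then so is $\rad_\eta(a')$ for all $a'\ge a$.

For $g\in\Sigma$, the point $\rad_\eta(b(g)+C_0+r+s+1)$ is thick. Indeed, otherwise (P1) would put $-a$ in $T(c)$ for every $a$ between $b(g)+C_0+r$ and $b(g)+C_0+r+s+1$, contradicting $|T(c)|\le s$. In the parabolic case $\rad_\eta(a)$ is not thick when $a$ is very negative. So in all cases $b_0=\inf_\Sigma b(g)$ is finite, and
\[
y=\rad_\eta(b_0+C_0+r+s+2)
\]
is thick. Therefore a ball of radius $\delta$ contains $g^{-1}y$ for at most $q$ elements $g\in E$.

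We claim that the points $g^{-1}y$, for $g\in\Sigma$, lie in at most $C(s+r)$ balls of radius $s+r+C$. Such a ball is covered by $Ce^{m(s+r)}$ balls of radius $\delta$, so the claim implies the lemma.

If the inequality in (P2) holds for $\zeta=g\xi$, then \eqref{eq:monotone} gives $d(\rad_\eta(b_0),g\,\rad_\xi(b_0))\le C$. So $g^{-1}y$ is within $s+r+C$ of $\rad_\xi(b_0)$.

For the remaining $g$, the core is a line and $b_0\le1$. Then $g^{-1}y$ is within $s+r+C$ of $g^{-1}\rad_\eta(0)\in Z$. By \eqref{eq:axial}, this last point is within $s+r+(q+1)l+C$ of $\rad_\xi(0)$. If $l\le2$, such points lie in $C(s+r)$ unit intervals. If $l>2$, then $l$ is the least positive translation length in $E$. An $E$-orbit in $Z$ is then a union of at most two progressions of step $l$, and the same bound holds. This proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Lemmas~\ref{lem:upper} and~\ref{lem:lower} give
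\begin{equation}\label{eq:both}
\gamma\,\calE_*\le C\ell\,\bigl(2^{-r}+\sqrt{r\epsilon}\bigr).
\end{equation}
For a generic pair, Lemma~\ref{lem:count} gives $\sum_{g\in E}e^{-2n\calE(\eta,g\xi)}\le Ce^{nr}$. By Jensen's inequality,
\[
H(\rho)\le2n\sum_{g\in E}\rho(g)\,\calE(\eta,g\xi)+nr+C.
\]
Thus $H(\rho)-Cr\le2n\calE_*$, and (1) follows from \eqref{eq:both}.

For (2), take $r=1$, and note that $l\le\lambda$. The points $\rad_\xi(0)$ and $g^{2q+3}\rad_\xi(0)$ are at distance $(2q+3)\lambda$. By \eqref{eq:axial} and the triangle inequality,
\[
\calE(\eta,\xi)+\calE(\eta,g^{2q+3}\xi)\ge\lambda-C .
\]
So $\calE_*\ge\min\{\rho(1),\rho(g^{2q+3})\}(\lambda-C)$, and \eqref{eq:both} applies, since $\epsilon\le m$.
\end{proof}

\section{Strict inequality for a single walk}\label{sec:strict}

Here we prove the statement needed for the limit walk. No assumption on torsion is made.

\begin{theorem}\label{thm:strict}
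If $\mu$ is finitely supported and its support generates a non-elementary discrete subgroup $\G<G$, then $\dim\nu<m$.
\end{theorem}

Throughout the section, $R=\max\{d(o,go):g\in\supp\mu\}$.

\subsection{The harmonic current}

Let $\bbP_x$ be the law of the path $(xw_j)_{j\in\Z}$, and let $\bbQ=\sum_{x\in\G}\bbP_x$. This measure is invariant under $\G$ and under the time shift. A \emph{clock} is a measurable integer-valued function $\tau$, defined on a shift-invariant set of paths, that decreases by one under the shift. The first time at which the distance to $o$ is minimal is an example.

On shift-invariant events, the measure $\bbQ(\,\cdot\cap\{\tau=0\})$ does not depend on the clock. To see this, partition the event according to the difference of two clocks, and use shift invariance. Let $J$ be the image of this measure under the endpoint map $(\xi^-,\xi^+)$. Translation by $\G$ only changes the clock, so $J$ is $\G$-invariant.

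\begin{lemma}\label{lem:liouville}
If $\dim\nu=m$, then $\G$ is a lattice, and $J$ is a positive multiple of the $G$-invariant measure $|\eta-\xi|^{-2m}\,d\eta\,d\xi$.
\end{lemma}

This is an instance of the principle that maximal entropy forces horospherical invariance \cite{MT}. We give a direct proof.

\begin{proof}
Let $\psi\in C_c(T^1X)$ and $\phi=\sum_{x\in\G}\psi\circ x$. The function $\phi$ is bounded and uniformly continuous. Cut the geodesic $c$ at the times $t_j$ of Section~\ref{subsec:walks}. With oriented integrals, shift invariance gives
\begin{equation}\label{eq:unfold}
\begin{aligned}
\int\psi\,dJ\,dt
&=\sum_{j\in\Z}\int_{\{\tau=0\}}\int_{t_j}^{t_{j+1}}\psi(\dot c(t))\,dt\,d\bbQ\\
&=\int\int_{t_0}^{t_1}\psi(\dot c(t))\,dt\,d\bbQ
=\bbE\int_{t_0}^{t_1}\phi(\dot c(t))\,dt .
\end{aligned}
\end{equation}
All sums converge absolutely, because $|t_1-t_0|\le R$. So $J$ is locally finite, and $J\otimes dt$ induces a measure on $\G\backslash T^1X$ of total mass $\bbE(t_1-t_0)=\ell(\mu)$.

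Identify $G$ with the frame bundle of $X$, so that $T^1X=G/M$ with $M=O(m)$. Let $\mathfrak m$ be the $M$-invariant probability measure on $\G\backslash G$ that lifts a multiple of $J\otimes dt$. Write $u_\xi$ for translation by $\xi$ and $a_t$ for dilation by $e^{-t}$. The geodesics $c$ and $c_{\xi^+}$ are asymptotic. So \eqref{eq:unfold} and the ergodic theorem give, for $\phi\in C_c(\G\backslash G)$,
\[
\int\phi\,d\mathfrak m=\lim_{T\to\infty}\frac1T\int_0^T\!\!\int_M\int\phi(u_\xi a_t\kappa)\,d\nu(\xi)\,d\kappa\,dt .
\]
Fix $v\in\R^m$. Since $u_\xi a_t\kappa u_v=u_{\xi+e^{-t}\kappa v}\,a_t\kappa$, right translation by $u_v$ amounts to translating $\nu$ by a vector of length $e^{-t}|v|$.

Fix a large integer $r$, and for each large $t$ choose $k$ with $2^{-k-r-1}<e^{-t}\le2^{-k-r}$. Replacing $\nu$ by $\nu^{(k+2r)}$ in the inner integral causes an error that tends to zero as $r\to\infty$, uniformly in $t$. By Lemma~\ref{lem:scales} with $\epsilon=0$, we may then replace $\nu^{(k+2r)}$ by $\nu^{(k)}$, with an error that vanishes as $T\to\infty$. Finally, the translation changes $\nu^{(k)}$ by $O(|v|2^{-r})$ in total variation. Letting $r\to\infty$ shows that $\mathfrak m$ is invariant under every $u_v$.

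The hitting measure of $\check\mu$ also has dimension $m$, and its current is the flip of $J$. So $\mathfrak m$ is invariant under the opposite horospherical subgroup too. These two subgroups and $M$ generate $G$. Hence $\mathfrak m$ is a finite Haar measure, and the lemma follows.
\end{proof}

\subsection{A hyperplane in random position}

Let $W$ be the hyperplane bounded by the unit sphere of $\R^m$. Let $U^+$ be the open unit ball and $U^-$ the complement of its closure. Let $X^+$ be the closed half-space bounded by $W$ that faces $U^+$. For a coset $\omega\in G/\G$, viewed as a subset of $G$, put
\[
Y(\omega)=\{y\in\omega: yo\in X^+,\ d(yo,W)\le R\}.
\]

\begin{lemma}\label{lem:kernel}
If $\G$ is a lattice, then there are $\omega\in G/\G$ and a bounded Borel function $F$ on $U^+$, not zero Lebesgue almost everywhere, such that
\[
\int_{U^+}F\,d(y_*\nu)=0\quad\text{for all }y\in Y(\omega).
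\]
\end{lemma}

\begin{proof}
Choose a torsion-free cocompact lattice $\Lambda<\Isom(W)$, which exists by \cite{Bor}, and extend it to $X$ preserving the sides of $W$. Let $D\subset W$ be a bounded Borel fundamental domain. Choose $\omega$ at random according to the invariant probability measure on $G/\G$. Let $Y_0(\omega)$ consist of those $y\in Y(\omega)$ for which $yo$ projects into $D$. These are the points of $\omega$ in a fixed bounded subset of $G$, so $\beta=\bbE\,\#Y_0(\omega)$ is finite.

Orthogonal projection identifies $U^+$ with $W$. Split the part of $U^+$ over $D$ into $K>\beta$ Borel sets $B_1,\dots,B_K$ of positive measure. Their $\Lambda$-translates form a partition $\mathcal B$ of $U^+$. The law of $\omega$ is $\Lambda$-invariant. So, for every nonnegative measurable function $\Phi(\omega,y,B)$ that is invariant under the diagonal action of $\Lambda$, we have the mass transport identity
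\begin{equation}\label{eq:transport}
\bbE\sum_{i=1}^K\ \sum_{y\in Y(\omega)}\Phi(\omega,y,B_i)=\bbE\sum_{y\in Y_0(\omega)}\ \sum_{B\in\mathcal B}\Phi(\omega,y,B).
\end{equation}
Taking $\Phi=y_*\nu(B)$ shows that $s_B=\sum_{y\in Y(\omega)}y_*\nu(B)$ is almost surely finite for every $B$. The matrix
\[
\mathsf T_{y,B}=\frac{y_*\nu(B)}{1+s_B}
\]
is nonnegative, with row and column sums at most $1$. It therefore defines a bounded operator $\mathsf T\colon\ell^2(\mathcal B)\to\ell^2(Y(\omega))$.

Suppose that $\mathsf T$ is almost surely injective. The partial isometry $\mathsf V$ in its polar decomposition is then an isometry. It is the strong limit of $\mathsf T(\mathsf T^*\mathsf T+t)^{-1/2}$ as $t\downarrow0$, so it depends measurably and equivariantly on $\omega$. Its columns have norm $1$, and its rows have norm at most $1$. Applying \eqref{eq:transport} to $|\mathsf V_{y,B}|^2$ gives $K\le\beta$, a contradiction.

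So for some $\omega$ there is a nonzero $v\in\ker\mathsf T$, and we take $F=\sum_Bv_B(1+s_B)^{-1}\mathbf 1_B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strict}]
Suppose that $\dim\nu=m$. By Lemma~\ref{lem:liouville}, $\G$ is a lattice and $J$ is $G$-invariant. Take $\omega=g\G$ and $F$ from Lemma~\ref{lem:kernel}. Since $J=g_*J$, we may compute $J$ using paths in $\omega$.

On paths from $U^-$ to $U^+$, use the time of first entrance into $X^+$ as the clock. The entrance point lies in $Y(\omega)$. Under $\bbP_y$ the past and the future are independent, so
\[
J|_{U^-\times U^+}=\sum_{y\in Y(\omega)}\alpha_y\otimes(y_*\nu)|_{U^+},
\]
where $\alpha_y(B)$ is the $\bbP_y$-probability that $\xi^-\in B$ and that the path avoids $X^+$ at all negative times.

For compact $B\subset U^-$, the measure $J(B\times U^+)$ is finite. We may thus integrate term by term, obtaining $\int_{B\times U^+}F(\xi)\,dJ(\eta,\xi)=0$. By Lemma~\ref{lem:liouville},
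\[
\int_{U^+}F(\xi)\,|\eta-\xi|^{-2s}\,d\xi=0\quad\text{for all }|\eta|>1
\]
when $s=m$. The Laplacian of $|x|^{-2s}$ on $\R^m\setminus\{0\}$ is $2s(2s+2-m)|x|^{-2s-2}$, so the same holds for every integer $s\ge m$. By the Weierstrass theorem, we may replace the kernel by any continuous function of $|\eta-\xi|$, in particular by a Gaussian. The convolution of $F$ with a Gaussian is real analytic and vanishes on an open set, hence everywhere. So $F=0$ almost everywhere, a contradiction.
\end{proof}

\section{Proof of the uniform gap}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Suppose the theorem fails. Then there are measures $\mu_k$ with at most $N$ atoms, generating non-elementary groups $\G_k\in\mathscr G$, whose hitting measures $\nu_k$ satisfy
\[
\epsilon_k=m-\dim\nu_k\longrightarrow0 .
\]
We pass to subsequences freely, and assume $\epsilon_k\le1/2$. Implied constants may depend on the sequence, but not on $k$.

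\medskip\noindent\textbf{Step 1: the dominant atoms generate groups of bounded order.}
Write $\gamma_k=\gamma(\mu_k)$. We may assume that the number of atoms is constant, and label them $g_{k,i}$ so that each ratio $\mu_k(g_{k,i})/\gamma_k$ converges in $[0,\infty]$. Call an atom \emph{dominant} if this limit is infinite. Let $A_k$ be the group generated by the dominant atoms; it is trivial if there are none. By the definition of $\gamma_k$, it is elementary for large $k$.

Let $E_k$ be any elementary subgroup of $\G_k$ containing $A_k$, and define $p_k,\rho_k,\sigma_k$ by \eqref{eq:rho}. No atom outside $E_k$ is dominant, so
\begin{equation}\label{eq:pk}
\gamma_k\le p_k=O(\gamma_k).
\end{equation}
We claim that, for each fixed $j$ such that $\#A_k\ge j$ for all large $k$,
\begin{equation}\label{eq:spread}
\max\rho_k\le1/j+o(1).
\end{equation}
To see this, pair the identity $\rho_k=p_k\delta_1+\rho_k*\mu_k|_{E_k}$ with $\rho_k$ in $\ell^2(E_k)$. This gives
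\[
p_k\|\rho_k\|_2^2+\frac12\sum_{g\in E_k}\mu_k(g)\,\|\rho_k-\rho_k*\delta_g\|_2^2=p_k\,\rho_k(1)\le p_k .
\]
By \eqref{eq:pk}, $\|\rho_k-\rho_k*\delta_g\|_2\to0$ for dominant $g$. From a point where $\rho_k$ is maximal, at least $j$ points can be reached by at most $j$ right multiplications by dominant atoms and their inverses. At each of them $\rho_k\ge\max\rho_k-o(1)$. This proves \eqref{eq:spread}.

Now suppose that $\#A_k\to\infty$, allowing $A_k$ to be infinite. Take $E_k=E(A_k)$. By \eqref{eq:spread}, $H(\rho_k)\to\infty$. By \eqref{eq:inducedentropy} and \eqref{eq:pk},
\[
\ell(\mu_k)/\gamma_k=O(H(\rho_k)).
\]
Divide the inequality in Proposition~\ref{prop:key}(1) by $\gamma_kH(\rho_k)$, and let $k\to\infty$ with $r$ fixed. We get $1=O(2^{-r})$, with an implied constant independent of $r$. This is false for large $r$. So we may assume that $\#A_k$ is finite and constant.

\medskip\noindent\textbf{Step 2: reduction to the case $\inf\gamma_k>0$.}
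Take $E_k=A_k$. By \eqref{eq:spread}, $\rho_k$ is asymptotically uniform on $A_k$. The measure $\rho_k*\sigma_k$ has at most $N\cdot\#A_k$ atoms, which generate $\G_k$, and its hitting measure is $\nu_k$. Consider the elements $ag$ with $a\in A_k$, $g\notin A_k$ and $\mu_k(g)\ge\gamma_k$. They generate a non-elementary group. By \eqref{eq:pk}, their masses under $\rho_k*\sigma_k$ are bounded away from zero.

After replacing $\mu_k$ by $\rho_k*\sigma_k$ and increasing $N$, we may therefore assume that $\inf\gamma_k>0$. Relabel the atoms so that each weight $\mu_k(g_{k,i})$ converges. Let $S_k$ be the set of atoms whose limiting weight is positive. For large $k$ it generates a non-elementary group.

\medskip\noindent\textbf{Step 3: the sets $S_k$ are bounded up to conjugation.}
We have $\ell(\mu_k)\le2h(\mu_k)\le2\log N$. The measure $\tilde\mu_k=\frac12(\mu_k+\mu_k^{*2})$ has drift $\frac32\ell(\mu_k)$, and $\gamma(\tilde\mu_k)\ge\gamma_k/2$.

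Suppose that $g\in S_k\cup S_k^2$ has translation length $\lambda\ge1$. Apply Proposition~\ref{prop:key}(2) to $\tilde\mu_k$ and $E=E(\langle g\rangle)$. Here
\[
\rho(1)\ge p\ge\gamma_k/2\qquad\text{and}\qquad\rho(g^{2q+3})\ge p\,\tilde\mu_k(g)^{2q+3},
\]
and both are bounded away from zero. Hence $\lambda=O(1)$.

By (F3), we may conjugate $\mu_k$ so that all the sets $S_k$ lie in one compact subset of $G$, and then assume that their elements converge. Together with the limiting weights, the limits define a finitely supported probability measure $\mu_\infty$. Let $\G_\infty$ be the group generated by its support.

\medskip\noindent\textbf{Step 4: the limit group is discrete and non-elementary.}
Choose an open neighborhood $V$ of the identity in $G$ so small that every $g\in V\setminus\{1\}$ has order greater than $q$, and that $g$ and $sgs^{-1}$ move $o$ by at most $\ep_0$ for all $g\in V$ and $s\in\bigcup_kS_k$. If $\G_k\cap V$ contained some $g\ne1$, then (F1) and Lemma~\ref{lem:maximal} would give $S_k\subset E(\langle g\rangle)$. This is impossible, so $\G_k\cap V=\{1\}$.

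It follows that $\G_\infty\cap V=\{1\}$, so $\G_\infty$ is discrete. It also follows that each relation among the limit generators holds among the corresponding elements of $S_k$ for large $k$. If $\G_\infty$ were elementary, it would be virtually abelian and finitely presented. Then $\langle S_k\rangle$ would be a quotient of it for large $k$, a contradiction.

\medskip\noindent\textbf{Step 5: the limit has full dimension.}
Fix $j$. Words of length $j$ that agree in $\G_\infty$ agree in $\G_k$ for large $k$. There are boundedly many words of length $j$ involving an atom outside $S_k$, and their total mass tends to zero. Thus $\limsup_kH(\mu_k^{*j})\le H(\mu_\infty^{*j})$. Dividing by $j$ and taking the infimum,
\begin{equation}\label{eq:husc}
\limsup_k h(\mu_k)\le h(\mu_\infty).
\end{equation}

Every weak limit of $\nu_k$ is $\mu_\infty$-stationary. So $\nu_k$ converges to the hitting measure $\nu_\infty$, which has no atoms. The sets $\{\xi:(x\mid\xi)_o>t\}$ have visual diameter $O(e^{-t})$, uniformly in $x\in X$. Hence there is $t$ such that, for large $k$, all of them have $\nu_k$-measure at most $1/2$. We have $b_\xi(x)\ge-d(o,x)$ everywhere, and $b_\xi(x)\ge d(o,x)-2t$ outside this set. Therefore
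\[
\int b_\xi(x)\,d\nu_k(\xi)\ge-2t\quad\text{for all }x\in X.
\]
In \eqref{eq:furstenberg}, the atoms outside $S_k$ thus contribute at least $-o(1)$. The contribution of $S_k$ converges to $\ell(\mu_\infty)$. So
\begin{equation}\label{eq:llsc}
\liminf_k\ell(\mu_k)\ge\ell(\mu_\infty).
\end{equation}
Since $h(\mu_k)=(m-\epsilon_k)\ell(\mu_k)$, the inequalities \eqref{eq:husc} and \eqref{eq:llsc} give $h(\mu_\infty)\ge m\,\ell(\mu_\infty)$. This contradicts Theorem~\ref{thm:strict}. \qed

\subsection{Green metrics}\label{subsec:green}

\begin{proof}[Proof of Corollary~\ref{cor:green}]
Put $D=\Dil(d,d_\mu)$ and $D'=\Dil(d_\mu,d)$. By \cite[Lemma~2.5]{CMGR},
\[
d\le D\,d_\mu+O(1)\qquad\text{and}\qquad d_\mu\le D'd+O(1).
\]
Since $d_\mu(1,g)\le-\log\mu^{*j}(g)$ for every $j$, the first inequality gives $\ell(\mu)\le Dh(\mu)$.

By the second inequality, the expected number of visits of the walk to the $d$-ball of radius $t$ is at least a constant times $e^{(m-D')t}$. On the other hand, $\|\mu^{*j}\|_2$ decays exponentially because $\G$ is non-amenable. By Cauchy--Schwarz, this expected number is therefore $O(t)$. So $D'\ge m$, and
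\begin{equation}\label{eq:Delta}
\Delta([d_\mu],[d])=\log(DD')\ge\log\frac{m}{\dim\nu}.
\end{equation}
Theorem~\ref{thm:main} with $q=1$ completes the proof.
\end{proof}

Finally, \cite[Theorem~8.1]{CMGR} provides finitely supported walks for which the left side of \eqref{eq:Delta} tends to zero. Their dimensions tend to $m$. So the constant in Theorem~\ref{thm:main} must tend to zero as $N\to\infty$.

\end{document}
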